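\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clai}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dens}{dens}

\title{The sharp volume of spheres and thin annuli in finitely generated
groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an infinite group of polynomial growth of degree $d$, with a
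finite symmetric generating set $U\ni 1$. We prove that
$$\frac{|U^{n+1}\smallsetminus U^n|}{|U^n|}\leq \frac Cn$$
for every $n\geq1$, so that all spheres have size comparable to $n^{d-1}$.
This answers a question of Tessera for word metrics on finitely generated
groups. More precisely, we show that Pansu's asymptotic formula for balls
remains valid for annuli whose width tends to infinity, however slowly, with
a relative error bounded by a negative power of the width. The same holds in
all vertex-transitive graphs of polynomial growth. As an application, we
obtain a mean ergodic theorem for averages over thin annuli.
\end{abstract}

\section{Introduction}

Let $G$ be an infinite finitely generated group of polynomial growth, and let
$U$ be a finite symmetric generating set containing $1$. By the theorems of
Gromov \cite{Gr} and Pansu \cite{Pa}, $|U^n|\sim cn^d$ for some $c>0$ and some
integer $d\geq 1$. One therefore expects the sphere of radius $n$ to have
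about $n^{d-1}$ elements. An asymptotic formula cannot be differentiated,
however, and it does not exclude exceptional radii with much larger spheres.

Tessera \cite{Te} proved that
\begin{equation}\label{tess}
|U^{n+1}\smallsetminus U^n|\leq Cn^{-\delta}|U^n|
\end{equation}
for some $\delta>0$ (see also Colding and Minicozzi \cite{CM}). He observed
that $\delta=1$ works for abelian groups, and asked whether it works for all
compactly generated groups of polynomial growth \cite[\S4]{Te}. He also
pointed out that $\delta=1$ fails for certain graphs quasi-isometric to
$\Z^2$, so that no coarse argument can settle the question.

Explicit exponents have come from error terms in Pansu's theorem. Stoll
\cite{St} obtained the error term $O(n^{d-1})$ for $2$-step nilpotent groups.
In step $s\geq3$, Breuillard and Le Donne \cite{BL} obtained
$O(n^{d-2/(3s)})$, and Gianella \cite{Gi} improved this to $O(n^{d-1/s})$.
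Bodart \cite{Bo} gave error terms for virtually nilpotent groups. These
results yield $\delta=1$ for virtually $2$-step nilpotent groups, but at best
$\delta=1/s$ in higher step.

In this article we prove (\ref{tess}) with $\delta=1$ in every step. We obtain
it from an asymptotic formula for annuli: for some $\eps>0$,
$$|U^{n+r}\smallsetminus U^n|=c\big((n+r)^d-n^d\big)+O(r^{1-\eps}n^{d-1})
\qquad(1\leq r\leq n).$$
This is a statement about the increments of the error term $|U^n|-cn^d$. It
neither uses nor implies the bound $O(n^{d-1})$ for the error term itself,
which is discussed in \cite{BL}.

Here is the idea. In an abelian group, some generator occurs many times in any
long geodesic word, and these occurrences can be moved to the end. Erasing
them pushes a sphere into a smaller sphere by finitely many translations. In a
nilpotent group this fails at some points, which we call irregular. We show
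that on \emph{each} sphere the irregular points form a set of dimension
strictly smaller than $d-1$, in a suitable local sense. The other points can
be pushed inwards injectively. It follows that the volume of a thin annulus is
almost nonincreasing under small increases of the radius. The errors are
summable over scales, which allows us to compare thin annuli with thick ones.
No regularity of geodesics is assumed.

\section{Main results}

\subsection{The main theorem}

In a graph $X$ with a base vertex $o$, we write $B(n)$ and $S(n)$ for the sets
of vertices at distance at most $n$ and exactly $n$ from $o$.

\begin{thm}\label{main}
Let $X$ be an infinite, connected, locally finite, vertex-transitive graph of
polynomial growth of degree $d$. There exist $c_X>0$, $\eps>0$ and $C<\infty$
such that for all integers $1\leq r\leq n$,
$$\Big|\,|B(n+r)\smallsetminus B(n)|-c_X\big((n+r)^d-n^d\big)\Big|
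\leq Cr^{1-\eps}n^{d-1}.$$
\end{thm}

\begin{cor}\label{spheres}
There is $C<\infty$ such that $C^{-1}n^{d-1}\leq |S(n)|\leq Cn^{d-1}$ for all
$n\geq1$. In particular, (\ref{tess}) holds with $\delta=1$ for every finitely
generated group of polynomial growth and every finite symmetric generating set
$U\ni1$.
\end{cor}

The upper bound is the case $r=1$. For the lower bound, take for $r$ a large
constant and use $|S(n+j)|\leq(\deg X)^j|S(n)|$.

\subsection{Distance functions on nilpotent Lie groups}

Let $N$ be a simply connected nilpotent Lie group of step at most $s$, whose
Lie algebra is generated by $v_1,\ldots,v_k$. The associated \emph{polyhedral
metric} $d_N$ is the left-invariant sub-Finsler metric whose unit ball of
velocities is the convex hull of the vectors $\pm v_j$. For an interval $I$,
write $I^\eta=I+[-\eta,\eta]$.

The core of the paper is the following almost monotonicity property. It plays
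the role that Kneser's inequality for parallel sets \cite{Kn} plays in
Euclidean space.

\begin{thm}\label{mono}
There is $C_*=C_*(k,s)\geq1$ with the following property. Let $A\subset N$ be
compact and nonempty, and let $\nu(I)$ be the Haar measure of
$\{x: d_N(x,A)\in I\}$. Let $\eta>0$, $L\geq C_*$ and $n\geq2\eta L^{C_*}$.
Then for every interval $I\subset[n-\eta\sqrt L,n+\eta\sqrt L]$ and every
$0\leq t\leq\eta\sqrt L$,
$$\nu(I)\leq\Big(1+\frac{C_*}{\sqrt L}\Big)\nu(I^{10\eta}-t)
+\eta\sup_{\eta L\leq T\leq\eta L^{C_*}}\frac{\nu([n-T,n+T])}{T}.$$
\end{thm}

\subsection{Optimality}

By Corollary~\ref{spheres}, the exponent $\delta=1$ is optimal for every
infinite group of polynomial growth. Moreover, the width $r$ must tend to
infinity if Theorem~\ref{main} is to give an asymptotic equivalent. Indeed,
the trihexagonal tiling is a Cayley graph of
$\langle a,b\mid a^3,b^3,(ab)^3\rangle$, and there $|S(n)|/n$ tends to $5$
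along even $n$ and to $4$ along odd $n$ \cite{OEIS}.

\section{Consequences in ergodic theory}

\begin{cor}
Let $G$ and $U$ be as in the introduction. Let $1\leq r_n\leq n$ tend to
infinity, and put $A_n=U^{n+r_n}\smallsetminus U^n$. Then $(A_n)$ is a
F\o lner sequence. Consequently, for every ergodic measure-preserving action
of $G$ on a probability space $(Z,m)$ and every $f\in L^p(Z)$,
$1\leq p<\infty$, the averages $|A_n|^{-1}\sum_{g\in A_n}f\circ g^{-1}$
converge to $\int f\,dm$ in $L^p$.
\end{cor}

\begin{proof}
For $g\in U$ we have $|gU^j\vartriangle U^j|\leq2|S(j+1)|$. So
Corollary~\ref{spheres} gives $|gA_n\vartriangle A_n|\leq Cn^{d-1}$ and
$|A_n|\geq cr_nn^{d-1}$. The second assertion is the mean ergodic theorem for
F\o lner sequences.
\end{proof}

\section{Remarks and questions}

\begin{rem}
Every finite subset $A$ of $G$ has at least $c|A|^{(d-1)/d}$ boundary points
\cite{CS}. By Corollary~\ref{spheres}, \emph{every} ball is therefore optimal
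for the isoperimetric problem up to a constant factor. In \cite{Te} this is
obtained along a sequence of radii.
\end{rem}

\begin{que}
Does $\delta=1$ hold for all compact generating sets of non-discrete groups of
polynomial growth? We do not settle this part of Tessera's question. Our proof
uses that the limit norm is polyhedral.
\end{que}

\begin{que}
Is the sequence $|S(n)|/n^{d-1}$ always asymptotically periodic?
\end{que}

\section{Proofs}

We work in a free nilpotent group, where each generator can be rescaled
independently. In \S\ref{secdesc} we show that a distance function decreases
at almost full speed along a one-parameter subgroup issued near any given
point. In \S\ref{secrare} we deduce that irregular points are rare.
Theorems~\ref{mono} and~\ref{main} follow in \S\ref{secmono} and
\S\ref{secmain}.

\subsection{Preliminary observations}

Let $F$ be the free nilpotent Lie group of rank $k\geq2$ and step $s\geq2$.
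Its Lie algebra $\ff$ has generators $Y_1,\ldots,Y_k$. Let
$\pi=(\pi_1,\ldots,\pi_k)$ be the abelianization map, on $F$ or on $\ff$. We
denote by $d_F$ the polyhedral metric defined by the $Y_j$. Thus the length of
a horizontal path is the sum of the total variations of the $\pi_j$. Put
$|g|=d_F(1,g)$ and $D(t)=\{g:|g|<t\}$.

Any map $Y_j\mapsto u_jY_j$ extends to an endomorphism. We write $\delta_t$
for the one multiplying all the $Y_j$ by $t$. It multiplies distances by $t$,
and $\vol D(t)=t^Q\vol D(1)$ for some integer $Q$. For nonempty
$J\subset\{1,\ldots,k\}$, let $\delta^J_t$ multiply $Y_j$ by $t$ for $j\in J$
and fix the other generators. Let $\ff_J$ be the ideal generated by the $Y_j$,
$j\in J$, and let $F_J=\exp\ff_J$. A \emph{letter} is a vector $a=\pm Y_j$; we
then put $\pi_a=\pm\pi_j$ and $F_a=F_{\{j\}}$.

Until \S\ref{secmain}, $C$ and $c$ denote positive constants depending only on
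$F$, which may change from line to line. In particular, they do not depend on
the exponents called $K$ below. The meaning of ``large'' for the parameters
$L$ and $\rho$ may depend on these exponents.

Fix a Euclidean norm $\|\cdot\|$ on $\ff$ for which the multihomogeneous
components are orthogonal, and put $\|g\|=\|\log g\|$. We have the standard
estimates $\|g\|\leq C\max(|g|,|g|^s)$ and $|g|\leq C\max(\|g\|,\|g\|^{1/s})$.
On bounded sets, $d_F(g,g')\leq C\|\log g-\log g'\|^{1/s}$. Applying
$\delta_{1/t}$, we deduce
\begin{align}
d_F(e^{t\xi},e^{t\xi'})&\leq Ct\big(|\pi\xi-\pi\xi'|_1+1/t\big)^{1/s}
&&(t\geq1,\ \xi,\xi'\text{ bounded}),\label{E1}\\
|g^{-1}bg|&\leq C|b|^{1/s}t^{1-1/s}&&(|b|,|g|\leq t).\label{E2}
\end{align}

The first lemma is the usual volume estimate for porous sets.

\begin{lem}\label{holes}
In a space with a Borel measure $m$, let $V_t(q)$, for $q\in\Omega$ and $t>0$,
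be open sets, increasing in $t$, of measure $c_0t^p$. Assume that for
$t\geq t_0$, $V_t(q')\subset V_{Ct}(q)$ whenever $V_t(q)$ meets $V_t(q')$. Put
$V_t=\bigcup_qV_t(q)$. Call $t$ \emph{porous} if every $V_t(q)$ contains a set
of measure at least $ct^p$ disjoint from $V_{ct}$. If $l$ distinct intervals
$[4^i,4^{i+1})\subset[t_0,t_1]$ contain a porous $t$, then
$m(V_{t_0})\leq C'e^{-c'l}m(V_{t_1})$, where $C',c'>0$ depend only on
$c_0,p,C,c$.
\end{lem}

\begin{proof}
Let $t\geq t_0$ be porous, and take a maximal disjoint family among the
$V_t(q)$. The corresponding sets $V_{Ct}(q)$ cover $V_t$. Hence the holes of
this family fill a definite proportion of $V_t$, and
$m(V_{ct})\leq(1-c'')m(V_t)$. Iterate along well separated porous values.
\end{proof}

\begin{lem}\label{colours}
Colour the integers of $[0,4^l)$ with $p$ colours. For all but at most
$\log_4p$ indices $0\leq i<l$, two integers of the same colour have their
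difference in $[4^i,4^{i+1})$.
\end{lem}

\begin{proof}
Let $a_i$ be the largest number of integers of one colour in a half-open
interval of length $4^i$. Then $a_0=1$, $a_{i+1}\leq4a_i$ and $a_l\geq4^l/p$.
For an exceptional $i$ we have $a_{i+1}=a_i$.
\end{proof}

Let $\hh\subset\ff$ be a subalgebra, with lower central series $(\hh^j)$ and
orthogonal projection $p_\hh$. Consider the linear maps
$$\xi_1\otimes\cdots\otimes\xi_j\mapsto
[p_\hh\xi_1,[\ldots,p_\hh\xi_j]]\quad(1\leq j\leq s),\qquad
\xi\mapsto p_\hh\xi\bmod\ff_J\quad(\text{all }J).$$
The \emph{complexity} of $\hh$ is the sum of their ranks. It decreases
strictly when we pass to a proper subalgebra. We call $\hh$
\emph{$\rho$-nondegenerate} if all nonzero singular values of these maps are
at least $1/\rho$.

\begin{lem}\label{loj}
If $\rho$ is large and $\hh$ is not $\rho$-nondegenerate, then there is a
subalgebra $\hh'$ of smaller complexity with $\|p_\hh-p_{\hh'}\|\leq\rho^{-c}$.
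\end{lem}

\begin{proof}
Consider the projections onto those subalgebras for which each rank is at most
the corresponding rank for $\hh$. They form a compact semialgebraic set. On
it, the offending singular value is a continuous semialgebraic function $f$.
Only finitely many such sets and functions occur, so $f$ has a zero if $\rho$
is large. By \L ojasiewicz's inequality \cite[\S2.6]{BCR}, the distance to the
zero set of $f$ is at most $Cf^c$.
\end{proof}

Fix $J$ and put $Y=\sum_{j\in J}Y_j$. A horizontal path from $1$ is
\emph{positive} if $\pi_j$ is nondecreasing along it for all $j\in J$. Its
\emph{cost} is the sum of the variations of the $\pi_j$, $j\notin J$. Both
notions are preserved by $\delta^J_t$. Let $\Sigma$ be the set of points
having a neighbourhood made of endpoints of positive paths of uniformly
bounded cost. It is open, invariant under positive rescalings of the
generators, and stable under multiplication on either side by endpoints of
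positive paths. The following facts are classical in control theory (compare
\cite{Kr,La}).

\begin{lem}\label{semi}
{\rm(i)} Some $w_0\in F_J$ with $\pi(w_0)=\pi(Y)$ has a neighbourhood made of
endpoints of positive paths of cost at most $1$.

{\rm(ii)} The set $\Sigma e^{\R Y}$ generates $F$ as a semigroup.
\end{lem}

\begin{proof}
By Chow's theorem, some map
$(t_i)\mapsto e^{t_1Y_{j_1}}\cdots e^{t_lY_{j_l}}$ is a submersion somewhere.
Being polynomial, it is a submersion at a point with positive coordinates. So
$\Sigma\neq\emptyset$. Take a point of $\Sigma$ and multiply it by an element
of the subgroup generated by the $Y_j$, $j\notin J$, so as to land in $F_J$.
Rescaling the generators now gives (i).

The semigroup $W$ in (ii) is open. As $1\in\overline\Sigma$, the semigroup
$\overline W$ contains $e^{\R Y}$ and all endpoints of positive paths. For
$j\in J$ and $t>0$, it thus contains
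$e^{-tY_j}=\lim_l(e^{t(Y-Y_j)/l}e^{-tY/l})^l$. So $W$ is dense. For any $g$,
the open set $gW^{-1}$ meets $W$, whence $g\in W$.
\end{proof}

Finally, we will use the theorem of Stromquist and Woodall \cite{SW}:
\emph{given $l$ nonatomic probability measures on an interval and
$\alpha\in[0,1]$, some union of at most $l$ subintervals has measure $\alpha$
for each of them.} Adding multiples of Lebesgue measure, we see that such a
union can be chosen to carry the fraction $\alpha$ of the length and of the
increments of $l-1$ given Lipschitz functions.

\subsection{Descents and rays}\label{secdesc}

Let $h:F\to\R$ be $1$-Lipschitz. A \emph{descent} is a unit speed horizontal
path $\gamma$ with $h(\gamma(t))=h(\gamma(0))-t$. We first show that a long
descent stays close to a subgroup along which $h$ has an almost linear upper
bound. Step~2 of the proof adapts the correction procedure of Leonardi--Monti
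\cite{LM} and Hakavuori--Le Donne \cite{HL}. The alternative in Step~1 is
inspired by the latter paper. The use of interval splitting in Step~3 goes
back to Burago \cite{Bu}.

\begin{lem}\label{subgroup}
For every $K\geq s$ there is $K^*$ such that the following holds for large
$L$. Let $\gamma$ be a descent of length $L^{K^*}$ with $\gamma(0)=1$. Then
there exist
\begin{itemize}
\item $\rho\geq L$ with $P:=\rho^K\leq L^{K^*}$,
\item a $\rho$-nondegenerate subalgebra $\hh$ and a linear form $\ell$ on $\hh$,
\item a factorization $\gamma(t)=\beta(t)\sigma(t)$ on $[0,P]$, with
$\beta(t)\in\exp\hh$ and $|\sigma(t)|\leq\rho$,
\item a colouring of the ball $\{\xi\in\hh:\|\xi\|\leq P\}$ with at most
$\rho^C$ colours,
\end{itemize}
such that for all $t\leq P$ and all $\xi,\xi'$ in this ball,
\begin{equation}\label{lin}
h\big(e^{\xi-\xi'}\gamma(t)\big)\leq h(\gamma(t))-\ell(\xi-\xi')+C\rho .
\end{equation}
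If $\xi$ and $\xi'$ have the same colour, then $C\rho$ can be replaced by $1$.
\end{lem}

\begin{proof}
\emph{Step 1: the subalgebra.} In all factorizations, $\log\beta$ will be
Lipschitz. Write $\bar\beta=\log\beta\bmod\hh^2$. We look for $\rho\geq L$, a
$\rho$-nondegenerate $\hh$, times
$\rho^{K+1}=T_1<\cdots<T_{s+1}\leq L^{K^*}$ with $T_{j+1}\geq T_j^2$, and a
factorization on $[0,T_{s+1}]$ with $|\sigma|\leq\rho$, such that for
$1\leq j\leq s$:
\begin{quote}
$(*)$ the convex hull of the vectors $\pm(\bar\beta(t)-\bar\beta(T_j))$,
$t\in[T_j,T_{j+1}]$, contains the image of the ball of radius $T_j^{2s+3}$
of $\hh$.
\end{quote}
We prove by induction on $r$ that there is $K_r\geq1$ with this property: if
$\rho$ is large and $\gamma$ has a factorization on $[0,\rho^{K_r}]$, with
$|\sigma|\leq\rho$ and complexity at most $r$, then such data exist, with a
parameter at least $\rho$ and with $T_{s+1}\leq\rho^{K_r}$. We then start from
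$\hh=\ff$ and $\rho=L$. The case $r=0$ is trivial.

Let $A$ be large in terms of $K_{r-1}$. Suppose that $\hh$ is not
$\rho^A$-nondegenerate. Take $\hh'$ from Lemma~\ref{loj}, and put
$\beta'=\exp(p_{\hh'}\log\beta)$. Since the group law is polynomial,
$d_F(\beta,\beta')\leq1$ on $[0,(2\rho)^{K_{r-1}}]$. So the induction
hypothesis applies with $2\rho$.

Otherwise, replace $\rho$ by $\rho^A$, and put $T_1=\rho^{K+1}$ and
$T_{j+1}=T_j^{(2s+4)K_{r-1}}$. Suppose that $(*)$ fails for some $j$. Then
some linear form $\lambda$ of norm $1$ on $\hh$, vanishing on $\hh^2$,
satisfies $|\lambda(\bar\beta)|\leq2T_j^{2s+3}$ on $[0,T_{j+1}]$; here we use
$\|\beta\|\leq CT_j^s$ on $[0,T_j]$. Let $Z\in\hh$ be the unit vector with
$\lambda(Z)=1$. The path $\beta e^{-\lambda(\bar\beta)Z}$ lies in
$\exp\ker\lambda$ and stays within $T_j^{2s+4}$ of $\gamma$. So the induction
hypothesis applies with this parameter. In all cases, only a bounded power of
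the initial $\rho$ has been used.

\smallskip
\emph{Step 2: commutators are almost free.} Put $H^j=\exp\hh^j$ and
$$\Delta(y,t)=h(y\gamma(t))-h(\gamma(t)).$$
Since $\gamma$ is a descent, $\Delta$ is nondecreasing in $t$. Since $h$ is
$1$-Lipschitz,
\begin{equation}\label{jump}
\Delta(y,t)\leq\Delta\big(y\,\beta(t)w\beta(t)^{-1},t\big)
+|\sigma(t)^{-1}w\sigma(t)|.
\end{equation}
We claim that
\begin{equation}\label{comm}
\Delta(z,T_2)\leq1/2\qquad\text{for all }z\in H^2\text{ with }|z|\leq T_2^2.
\end{equation}
Let $2\leq j\leq s$ and $z\in H^j$, with $|z|\leq T_j^2$. Let $(e_\alpha)$ be
an orthonormal basis of $\hh$. By nondegeneracy,
$\log z=\sum_\alpha[e_\alpha,Z_\alpha]$ with $Z_\alpha\in\hh^{j-1}$ and
$\|Z_\alpha\|\leq C\rho T_j^{2s}$. By $(*)$ and Carath\'eodory's theorem,
there are times $T_j=t_0\leq t_1\leq\cdots\leq t_l\leq T_{j+1}$, with
$l\leq C$, and vectors $W_i\in\hh^{j-1}$ of norm at most $C\rho T_j^{-3}$,
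such that
$$-\log z\equiv\sum_{i=1}^l[\log\beta(t_i)-\log\beta(t_0),W_i]
\pmod{\hh^{j+1}}.$$
Put $w_i=e^{W_i}$ and $w_0=e^{W_0}=(w_1\cdots w_l)^{-1}$. Then
$W_0\equiv-\sum_{i\geq1}W_i$ modulo $\hh^j$. Modulo $H^{j+1}$, we have
$\beta w_i\beta^{-1}\equiv w_i\exp[\log\beta,W_i]$, and the last factor is
central. Hence
$$z'=z\prod_{i=0}^l\beta(t_i)w_i\beta(t_i)^{-1}$$
lies in $H^{j+1}$, and $|z'|\leq T_{j+1}^2$. Apply (\ref{jump}) at
$t_0,\ldots,t_l$ and monotonicity in between. This gives
$$\Delta(z,T_j)\leq\Delta(z',T_{j+1})+C(\rho^sT_j^{-3})^{1/s}.$$
The last term is small. As $H^{s+1}=\{1\}$ and $\Delta(1,\cdot)=0$, we get
(\ref{comm}).

\smallskip
\emph{Step 3: exchanging intervals.} By $(*)$, there is a linear map
$\xi\mapsto f_\xi$ from $\hh$ to the step functions on a fixed partition of
$[T_1,T_2]$ into at most $C$ intervals, with
$$\int f_\xi\,d\bar\beta=\xi\bmod\hh^2,\qquad
|f_\xi|\leq1/2\ \text{ when }\|\xi\|\leq P.$$
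Put $\ell(\xi)=\int f_\xi\,dt$. Let $\|\xi\|\leq P$, and apply the
Stromquist--Woodall theorem on each interval of the partition. We get a union
$E(\xi)$ of $l$ intervals with disjoint interiors, some possibly reduced to a
point, such that
$$\int_{E(\xi)}(d\bar\beta,dt)=\int_{T_1}^{T_2}(\tfrac12+f_\xi)\,(d\bar\beta,dt).$$
Here $l\leq C$ does not depend on $\xi$. Partition the closed ball of radius
$\rho$ of $F$ into at most $C\rho^Q$ cells of diameter at most $1/(4l)$. The
colour of $\xi$ is the ordered list of the cells containing $\sigma$ at the
$2l$ endpoints.

Consider two intervals $[a,b]$ and $[a',b']$, and let $y\in H^1$. From
$y\gamma(a)$, jump to $y\beta(a)\sigma(a')$. Follow a left translate of
$\gamma|_{[a',b']}$. Then jump to $y'\gamma(b)$, where
$y'=y\beta(a)\beta(a')^{-1}\beta(b')\beta(b)^{-1}$. This shows that
$$\Delta(y,a)\leq\Delta(y',b)+(b'-a')-(b-a)
+d_F(\sigma(a),\sigma(a'))+d_F(\sigma(b),\sigma(b')).$$
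Start from $y=e^{\xi-\xi'}$, and apply this successively with $[a,b]$ the
$i$-th interval of $E(\xi)$ and $[a',b']$ the $i$-th interval of $E(\xi')$.
Modulo $\hh^2$, $\log y$ changes in total by $\xi'-\xi$. So the final element
$z$ lies in $H^2$, and $|z|\leq CT_2$. The differences of lengths add up to
$-\ell(\xi-\xi')$. The jumps add up to at most $C\rho$, and to at most $1/2$
if the colours agree. We conclude by (\ref{comm}).
\end{proof}

\begin{defn}\label{ray}
Let $\rho$ and $T$ be powers of $4$. A \emph{$(\rho,T)$-ray} at $q\in F$
consists of a set $J$ and a vector $\xi\in\ff_J$ with the following
properties, where $u=\pi(\xi)$.
\begin{itemize}
\item[(R1)] We have $|u|_1\geq1$, $1/\rho\leq|u_j|\leq\rho$ for $j\in J$, and
$\|\phi_u^{-1}\xi\|\leq C_0$. Here $\phi_u$ multiplies $Y_j$ by $u_j$ for
$j\in J$ and fixes the other generators, and $C_0$ is the maximum of
$\|\cdot\|$ on the closure of $D(2k+1)$.
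\item[(R2)] For $0\leq\tau\leq T^2$, we have
$h(qe^{\tau\xi})\leq h(q)-\tau|u|_1+\rho$.
\item[(R3)] For all but at most $\log\rho$ \emph{exceptional} indices
$0\leq i<\log_4T$, some $\tau\in[4^i,4^{i+1})$ satisfies
$h(qe^{\tau\xi})\leq h(q)-\tau|u|_1+2$.
\end{itemize}
\end{defn}

\begin{lem}\label{rays}
For every integer $K\geq2$ there is $K^*$ such that the following holds for
large $L$. For every descent $\gamma$ of length $L^{K^*}$, there are
$\rho\geq L$ with $\rho^K\leq L^{K^*}$, and $t\leq\rho$, such that $\gamma(t)$
carries a $(\rho,\rho^K)$-ray.
\end{lem}

\begin{proof}
We may assume $\gamma(0)=1$. Let $K_1$ be large in terms of $K$. Apply
Lemma~\ref{subgroup} with the exponent $s^2K_1^{k+1}$, and call $\rho_1$ the
parameter obtained.

\emph{Most of the descent uses cheap letters.} For a unit vector $\xi\in\hh$,
(\ref{lin}) and (\ref{E1}) give
$$P\ell(\xi)\leq|e^{P\xi}|+C\rho_1\leq P|\pi\xi|_1+CP^{1-1/s}.$$
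By the Hahn--Banach theorem, there is $\lambda=\sum\lambda_j\pi_j$ with
$|\lambda_j|\leq1$ and
\begin{equation}\label{HB}
|\ell(\xi)-\lambda(\xi)|\leq CP^{-1/s}\|\xi\|\qquad(\xi\in\hh).
\end{equation}
For $t\leq P^{1/s^2}$ we have $\|\beta(t)\|\leq CP^{1/s}$. Taking $\xi=0$ and
$\xi'=\log\beta(t)$ in (\ref{lin}), we obtain
$t-\lambda(\gamma(t))\leq C\rho_1$.

For some $\rho_2=\rho_1^{K_1^i}$ with $0\leq i\leq k$, none of the $k$ numbers
$1-|\lambda_j|$ lies in $(\rho_2^{-K_1},\rho_2^{-1})$. Note that
$\rho_2^{K_1}\leq P^{1/s^2}$. Call a letter $a$ \emph{cheap} if
$1-\lambda(a)\leq\rho_2^{-K_1}$; the others satisfy $1-\lambda(a)\geq1/\rho_2$.
The \emph{mass} of $a$ on an interval is the positive variation of
$\pi_a\circ\gamma$ there. The quantity $t-\lambda(\gamma(t))$ is the sum of
the masses on $[0,t]$, weighted by $1-\lambda(a)$. So the letters which are
not cheap have total mass at most $C\rho_2^2$ on $[0,\rho_2^{K_1}]$.

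\emph{An almost closed loop.} Put $\eps_{k+1}=1/\rho_2$ and
$\eps_i=\eps_{i+1}^A$ for $0\leq i\leq k$, where $A$ is a large constant
depending only on $F$. Cover the closed ball of radius $\rho_1$ by
$p\leq\rho_2^C$ sets of diameter at most $\eps_0$. Among the first
$C\rho_2^2/\eps_0$ consecutive intervals of length $2p$, there is one on which
the letters that are not cheap have total mass at most $\eps_0$. In it we find
$t<t'\leq\rho_2^C$ with $t'-t\geq2$ and
$d_F(\sigma(t),\sigma(t'))\leq\eps_0$.

Let $w=\gamma(t)^{-1}\gamma(t')$, and let $m_j$ be the variation of
$\pi_j\circ\gamma$ on $[t,t']$. Choose $0\leq i\leq k$ such that no $m_j$ lies
in $(\eps_i,\eps_{i+1})$, and let $J=\{j:m_j\geq\eps_{i+1}\}$. Put
$\hh'=\Ad_{\sigma(t)}^{-1}\hh=\Ad_{\gamma(t)}^{-1}\hh$. The element
$$w\,\sigma(t')^{-1}\sigma(t)=\sigma(t)^{-1}\beta(t)^{-1}\beta(t')\sigma(t)$$
lies in $\exp\hh'$, and its image in $F/F_J$ has norm at most $C\eps_i$. By
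nondegeneracy, some $b\in\exp\hh'$ with $\|b\|\leq\rho_1^C\eps_i$ has the same
image. Dividing by $b$, we get $\xi\in\hh'\cap\ff_J$ with
$$d_F(w,e^\xi)\leq\eps_0+C(\rho_1^C\eps_i)^{1/s}\leq\eps_{i+1}^2.$$
The constants in this line do not depend on $A$, and the last inequality fixes
$A$.

Let $u=\pi(\xi)$ and $j\in J$. Then one of the letters $\pm Y_j$ is cheap,
$u_j$ has the sign of that letter, and $|u_j|/m_j$ is close to $1$. Hence
$|u|_1\geq1$ and $|\phi_u^{-1}w|\leq2k$. Since $\phi_u^{-1}$ is
$2/\eps_{i+1}$-Lipschitz, $|\phi_u^{-1}e^\xi|\leq2k+1$.

\emph{The ray.} Put $q=\gamma(t)$ and $\zeta=\Ad_q\xi\in\hh$. Then
$qe^{\tau\xi}=e^{\tau\zeta}\gamma(t)$ and $\|\zeta\|\leq\rho_2^C$. By
(\ref{HB}) and cheapness, $|\ell(\zeta)-|u|_1|\leq\rho_2^{C-K_1}$. Let $\rho$
be the power of $4$ in $[\rho_2^{C_1},4\rho_2^{C_1})$, where $C_1$ is a large
constant depending only on $F$. Then $t\leq\rho$ and (R1) holds. Put
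$T=\rho^K$ and $K_1=10KC_1$. Then $T^2\|\zeta\|\leq P$ and
$T^2|\ell(\zeta)-|u|_1|\leq1$, so (R2) follows from (\ref{lin}). For (R3),
give each integer $\tau\in[0,T)$ the colour of $\tau\zeta$ and apply
Lemma~\ref{colours}.
\end{proof}

\subsection{Irregular points are rare}\label{secrare}

\begin{defn}
A point $g\in F$ is \emph{$L$-regular} for the letter $a$ if
$$h(gz)\leq h(g)-\pi_a(z)+10\qquad\text{for all }z\in F_a\text{ with }|z|\leq L.$$
It is \emph{$L$-regular} if this holds for some letter.
\end{defn}

\begin{prop}\label{rare}
There are an integer $K\geq2$ and $\theta_0>0$, depending only on $F$, such
that the following holds for $\rho$ large, $T=\rho^K$ and every $1$-Lipschitz
$h$. Let $\Omega\subset D(2T)$ be a set on which $h$ varies by at most
$4\rho$. Suppose that each point of $\Omega$ carries a $(\rho,T)$-ray and is
not $3\rho$-regular. Then
$$\vol\big(\Omega D(2\rho)\big)\leq T^{Q-1-\theta_0}.$$
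\end{prop}

The rays make $\Omega$ transverse to a fixed family of lines, which accounts
for the exponent $Q-1$. The gain comes from two porosity arguments. Where
$\Omega$ is not close to the preimage under $\pi$ of a hyperplane, its
projection along these lines is porous. Where it is close to such a preimage,
it is porous inside the fibres of $\pi$.

\medskip
\noindent\textbf{Normalization.} Let $\eps>0$ be a small constant depending
only on $F$. Choose a ray at each point of $\Omega$. Split $\Omega$ into
classes so that, within a class, $J$ and the set of exceptional indices are
constant, $h$ varies by at most $1$, and $|u_j/\bar u_j-1|\leq\eps$ for
$j\in J$, where $\bar u$ comes from one member of the class. There are at most
$(eK)^{\log\rho}$ possible exceptional sets, hence at most $\rho^{C\log K}$
classes.

Fix a class and call it $\Omega$. Pull back $h$, $\Omega$ and the rays by the
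$\rho$-bi-Lipschitz automorphism $\phi_{\bar u}$, keeping the same names. Now
$\Omega\subset D(2\rho T)$. Since $F$ is doubling, it suffices to prove
\begin{equation}\label{goal}
\vol\big(\Omega D(\rho^{-2})\big)\leq\rho^CT^{Q-1-2\theta_0}
\end{equation}
with $C$ and $\theta_0$ independent of $K$, and then to take $K$ large.

Put $Y=\sum_{j\in J}Y_j$, $\Lambda=\sum_{j\in J}|\bar u_j|\pi_j$,
$\omega=|\bar u|_1\in[1,k\rho]$ and $\psi=h+\Lambda$. The functions $h$ and
$\Lambda$ are $\omega$-Lipschitz, and the hypotheses take the following form.
\begin{itemize}
\item[(a)] If $w$ is the endpoint of a positive path of cost $b$, then
$\psi(g)\leq\psi(gw)+b$ for all $g$.
\item[(b)] Each $q\in\Omega$ has a vector $\xi_q\in\ff_J$, with
$\|\xi_q\|\leq C$ and $|\pi\xi_q-\pi Y|_1\leq k\eps$, such that
$\psi(qe^{\tau\xi_q})\leq\psi(q)+\rho$ for $0\leq\tau\leq T^2$. For the values
of $\tau$ given by (R3), this holds with $2$ in place of $\rho$.
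\item[(c)] For each $q\in\Omega$, some $z\in F_J$ with $|z|\leq3\rho^2$
satisfies $\psi(qz)>\psi(q)+10$.
\end{itemize}

For $1\leq R\leq T$, put $\Omega_R=\delta^J_{1/R}\Omega$,
$h_R=h\circ\delta^J_R$ and $\psi_R=\psi\circ\delta^J_R=h_R+R\Lambda$. Then
$h_R$ is $R\omega$-Lipschitz and $\psi_R$ satisfies (a). The vector
$R\,\delta^J_{1/R}\xi_q$ has the same projection as $\xi_q$, and its norm is
no larger because $\xi_q\in\ff_J$. With this vector, again denoted by $\xi_q$,
the first part of (b) holds for $\psi_R$ and $\Omega_R$ in the range
$\tau\leq T^2/R$. A \emph{line} is a coset $ge^{\R Y}$.

\begin{clai}\label{transv}
Let $q,q'\in\Omega_R$ and $t\geq\rho$. If $qD(t)e^{\tau Y}$ meets $q'D(t)$,
then $|\tau|\leq Ct$.
\end{clai}

\begin{proof}
By symmetry, suppose that $\tau/t$ is large and positive. For $j\in J$ we have
$\tau-2t\leq\pi_j(q')-\pi_j(q)\leq4\rho T/R$, so $\tau\leq T^2/R$. By
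(\ref{E1}) and (\ref{E2}), $d_F(q',qe^{\tau\xi_q})\leq\tau/4$. By (b),
$h_R(qe^{\tau\xi_q})\leq h_R(q)-R\omega\tau/2+\rho$. Hence
$h_R(q')\leq h_R(q)-R\omega\tau/4+\rho<h_R(q)-1$, a contradiction.
\end{proof}

\begin{clai}\label{chain}
There is a constant $C_2$ with the following property. Let
$C_2\rho\leq t\leq T/R$, and let $q,q'\in\Omega_R$ satisfy $d_F(q,q')\leq10$
and $\psi_R(q)>\psi_R(q')+C_2t$. Then there is a ball of radius $ct$ such that
every line through it meets $qD(t)$ and misses $\Omega_RD(ct)$.
\end{clai}

\begin{proof}
Apply $\delta_{1/t}$ to the whole picture, and write $\Omega$ and $\psi$ for
the rescaled $\Omega_R$ and $\psi_R$ in this proof. Claim~\ref{transv} now
holds for all radii at least $1/C_2$. Costs in (a) are multiplied by $t$. By
(b) and (\ref{E1}), each $p\in\Omega$ has an associated point $p^*$ with
$$\psi(p^*)\leq\psi(p)+\rho,\qquad d_F(p^*,pe^{2Y})\leq C(\eps+1/t)^{1/s}.$$

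Fix a small constant $c_1$. By Lemma~\ref{semi}(ii), compactness of the closed
unit ball and a dilation, there are $c_2>0$ and a compact set
$\Sigma_0\subset\Sigma$ with this property: any two points $y,y'$ at distance
at most $c_2$ are joined by a chain $y=y_0,\ldots,y_l=y'$ in $yD(c_1)$, with
$l\leq C$ and
$$y_{i-1}^{-1}y_i\in\Sigma_0\,e^{[-1/4,1/4]Y}.$$
Since $t$ is large, we can apply this to $y=qe^Y$ and $y'=q'e^Y$.

Let $c_3$ be a much smaller constant. Suppose that each line $y_ie^{\R Y}$
meets $\Omega D(c_3)$, say $d_F(q_i,y_ie^{-\tau_iY})<c_3$ with $q_i\in\Omega$.
We take $q_0=q$ and $q_l=q'$. As $d_F(q,y_ie^{-Y})\leq Cc_1^{1/s}$,
Claim~\ref{transv} gives $|\tau_i-1|\leq1/2$. For $c_3$ and $\eps$ small and
$t$ large, $q_{i-1}^{-1}q_i^*$ is therefore as close as we wish to
$$e^{\tau_{i-1}Y}\,y_{i-1}^{-1}y_i\,e^{(2-\tau_i)Y}
\in e^{[0,2]Y}\Sigma_0\,e^{[0,2]Y}.$$
The set on the right is a compact subset of $\Sigma$. So $q_{i-1}^{-1}q_i^*$
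is the endpoint of a positive path of bounded cost, and
$$\psi(q_{i-1})\leq\psi(q_i^*)+Ct\leq\psi(q_i)+Ct.$$
Summing over $i$ contradicts the hypothesis if $C_2$ is large.

Thus some line $y_ie^{\R Y}$ misses $\Omega D(c_3)$. For small $c$, the lines
through $y_iD(c)$ meet $qD(1)$. If one of them met $\Omega D(c)$, it would do
so within bounded time, by Claim~\ref{transv}. By (\ref{E2}), $y_ie^{\R Y}$
would then meet $\Omega D(c_3)$, provided $c$ is small enough.
\end{proof}

From now on $R=T^{1-\kappa}$, where the constant $0<\kappa\leq1/2$ will be
chosen at the end. Let $\Omega'$ be the set of $q\in\Omega$ for which some
$q'\in\Omega$ satisfies
$$d_F(\delta^J_{1/R}q,\delta^J_{1/R}q')\leq10\quad\text{and}\quad
|\psi(q)-\psi(q')|>C_2T^\kappa.$$
Put $\Omega''=(\Omega\smallsetminus\Omega')D(\rho^{-2})$.

\medskip
\noindent\textbf{The set $\Omega'$.} The space of lines $F/e^{\R Y}$ has an
$F$-invariant measure. The lines meeting a ball of radius $t$ have measure
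$c_0t^{Q-1}$. For $q\in\delta^J_{1/R}\Omega'$, let $V_t(q)$ be the set of
lines meeting $qD(t)$. By Claim~\ref{transv}, Lemma~\ref{holes} applies with
$t_0=\rho$. By Claim~\ref{chain}, applied to $(q,q')$ or to $(q',q)$, every
$t\in[2C_2\rho,T^\kappa]$ is porous. So the measure of $V_\rho$ is at most
$\rho^CT^{-c\kappa}$ times that of $V_{T^\kappa}$.

The automorphism $\delta^J_R$ permutes the lines and multiplies their measure
by a constant. Moreover $D(1)\subset\delta^J_RD(\rho)$ and
$\delta^J_RD(T^\kappa)\subset D(T)$. Hence the lines meeting $\Omega'D(1)$
have measure at most $\rho^CT^{Q-1-c\kappa}$. By Claim~\ref{transv} with
$R=1$, each line spends time at most $C\rho$ in $\Omega'D(1)$. Therefore
\begin{equation}\label{first}
\vol\big(\Omega'D(1)\big)\leq\rho^CT^{Q-1-c\kappa}.
\end{equation}

\medskip
\noindent\textbf{The set $\Omega''$.} Let $M=F_J\cap[F,F]$ and
$M_t=\delta^J_t(M\cap D(1))$. Note that $\Lambda$ vanishes on $M$. Two points
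of $\delta^J_{1/R}(\Omega''M_R)$ lying in the same unit ball come from points
of $\delta^J_{1/R}(\Omega\smallsetminus\Omega')$ at distance at most $10$. So
the values of $R\Lambda=\psi_R-h_R$ at them differ by at most $CT^\kappa$. One
coefficient of $\Lambda$ is at least $1/k$. Hence this set fills a proportion
at most $CT^\kappa/R$ of any unit ball. The unit balls meeting it lie in
$\delta^J_{1/R}D(C\rho T)$. Averaging over them, we get
\begin{equation}\label{flat}
\vol(\Omega''M_R)\leq\rho^CT^{Q-1+2\kappa}.
\end{equation}

\begin{clai}\label{fibre}
Let $q\in\Omega''$, and let $i$ be a non-exceptional index with
$\rho^C\leq4^i<T$. There are $\tau\in[4^i,4^{i+1})$ and $m\in M$ with
$|m|\leq C$ such that
$$q\,\delta^J_\tau\big(m(M\cap D(c))\big)\cap\Omega''=\emptyset.$$
\end{clai}

\begin{proof}
Right multiplication by an element of $D(\rho^{-2})$ changes $h$ and $\psi$ by
$O(1/\rho)$. Conjugating $\xi_q$ and $z$ by this element, we transfer (b) and
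(c) to $\Omega''$. Thus $h$ varies by at most $2$ on $\Omega''$. Each
$g\in\Omega''$ has some $z\in F_J$ with $|z|\leq4\rho^2$ and
$\psi(gz)>\psi(g)+9$. Finally, there are $\tau\in[4^i,4^{i+1})$ and a bounded
$\xi\in\ff_J$ with $|\pi\xi-\pi Y|_1\leq k\eps$ and
$\psi(qe^{\tau\xi})\leq\psi(q)+3$.

Take $w_0$ from Lemma~\ref{semi}(i). Choose $w\in F_J$ within $k\eps$ of $w_0$
with $\pi(w)=\pi(\xi)$. Then $m=\delta^J_{1/\tau}(e^{\tau\xi})\,w^{-1}$ is a
bounded element of $M$. Suppose that $g=q\,\delta^J_\tau(mb)$ lies in
$\Omega''$ for some $b\in M\cap D(c)$, and let $z$ be associated with $g$.
Since $z\in F_J$ and $\tau\geq\rho^C$, the element $z'=\delta^J_{1/\tau}z$
satisfies $|z'|\leq c$. Now
$$(gz)^{-1}qe^{\tau\xi}=\delta^J_\tau(z'^{-1}b^{-1}w).$$
For $c$ and $\eps$ small, this is the endpoint of a positive path of cost at
most $1$. By (a), $\psi(gz)\leq\psi(q)+4$. But $\Lambda(g)=\Lambda(q)$, so
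$\psi(q)\leq\psi(g)+2$. This contradicts the choice of $z$.
\end{proof}

The automorphisms $\delta^J_t$ contract $M$ as $t\to0$. So Lemma~\ref{holes}
applies, in each coset of $M$, to the sets $V_t(q)=qM_t$ with $q\in\Omega''$.
Halving the radius of the hole in Claim~\ref{fibre}, we see that $C4^i$ is
porous for each index $i$ as in that claim. At least $\log_4R-C\log\rho$ of
these values lie in $[1,R/4]$. Integrating over $F/M$, we find
$$\vol(\Omega'')\leq\rho^CR^{-c_4}\vol(\Omega''M_R),$$
where $0<c_4\leq1$ does not depend on $\kappa$. Take $\kappa=c_4/8$. As
$R\geq\sqrt T$, (\ref{flat}) gives $\vol(\Omega'')\leq\rho^CT^{Q-1-c_4/4}$.
Together with (\ref{first}), this proves (\ref{goal}) and
Proposition~\ref{rare}. \qed

\subsection{The case of Lie groups: proof of Theorem~\ref{mono}}\label{secmono}

We may assume $k,s\geq2$ and, after rescaling the $v_j$, that $\eta=1$. Let
$\Theta$ be the supremum in the statement. Let $\varphi:F\to N$ send $Y_j$ to
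$v_j$. For measurable $E\subset N$, right invariance of Haar measure gives
\begin{equation}\label{aver}
\vol(E)\vol D(T)=\int_N\vol\{g\in D(T):x\varphi(g)\in E\}\,dx.
\end{equation}
Put $f=d_N(\cdot,A)$ and $h_x(g)=f(x\varphi(g))$. Each $h_x$ is $1$-Lipschitz.
Lifting geodesics, we see that it has a descent of length $h_x(g)$ from every
$g$. Being regular and carrying a ray depend only on the point
$x\varphi(g)\in N$. Take $K$ from Proposition~\ref{rare}, then $K^*$ from
Lemma~\ref{rays}, and let $C_*>K^*$ be large.

\medskip
\noindent\textbf{The irregular set.} Let $Z\subset N$ be the set of points
with $|f-n|\leq L$ which are not $L$-regular, and let $Z'=Z\varphi(D(L))$. We
claim that
\begin{equation}\label{Zsmall}
\vol(Z')\leq\Theta.
\end{equation}
Let $x\in Z$ and $h=h_x$. Lemma~\ref{rays} gives $\rho\geq L$ and a point
$q=\gamma(t)$, $t\leq\rho$, on a descent from $1$, which carries a
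$(\rho,T)$-ray with $T=\rho^K$. This point is not $3\rho$-regular. Otherwise,
for some letter $a$ and all $z\in F_a$ with $|z|\leq L$, we would have
$$h(z)\leq h(q\cdot q^{-1}zq)+t\leq h(1)-\pi_a(z)+10.$$
So $Z'$ is covered by the sets $Z_\rho\varphi(D(2\rho))$, where $Z_\rho$
consists of the points with $|f-n|\leq2\rho$ which carry a $(\rho,T)$-ray and
are not $3\rho$-regular.

Apply (\ref{aver}) to one of these sets. By Proposition~\ref{rare}, the
integrand is at most $T^{Q-1-\theta_0}$. It vanishes unless
$|f(x)-n|\leq2T$. Hence this set has volume at most $CT^{-\theta_0}\Theta$.
Summing over the powers $\rho\geq L$ of $4$ with $\rho^K\leq L^{K^*}$ gives
(\ref{Zsmall}).

\medskip
\noindent\textbf{Pushing regular points inwards.} Let $x\notin Z'$, and
suppose that $h=h_x$ takes a value in $I$ on $D(L/8)$. Then all points of
$D(L/4)$ are $L$-regular.

For a letter $a=\pm Y_j$, let $r_a$ be the endomorphism of $F$ which kills
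$Y_j$ and fixes the other generators. For $g\in F$, put
$$h^a(g)=\inf_q\big(h(q)-\pi_a(q^{-1}g)+|r_a(q^{-1}g)|\big),$$
where $q$ ranges over the points of $D(L/4)$ which are $L$-regular for $a$. We
discard the letters for which there is no such point. Since
$|\pi_a(b)|+|r_a(b)|\leq|b|$ for all $b$, the function $h^a$ is $1$-Lipschitz.
It also satisfies the exact identity $h^a(ge^{ta})=h^a(g)-t$.

Let $\tilde h=\min_ah^a$. Then
\begin{equation}\label{approx}
\tilde h\leq h\leq\tilde h+10\quad\text{on }D(L/4).
\end{equation}
For the first inequality, take $q=g$. For the second, write
$q^{-1}g=z\,r_a(q^{-1}g)$, where $z\in F_a$ and $|z|\leq L$, and use the
regularity of $q$.

Order the letters. Let $a(g)$ be the first letter with $h^a(g)=\tilde h(g)$,
and put $\Phi(g)=ge^{ta(g)}$. From $g$ to $\Phi(g)$, the function $h^{a(g)}$
decreases by exactly $t$, and every other $h^a$ decreases by at most $t$.
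Hence
$$\tilde h(\Phi(g))=\tilde h(g)-t\quad\text{and}\quad a(\Phi(g))=a(g).$$
So $\Phi$ is injective. It is piecewise a right translation, and thus
preserves volume. With (\ref{approx}), we obtain
$$\vol\{g\in D(L/8):h_x(g)\in I\}\leq
\vol\{g\in D(L/8+t):h_x(g)\in I^{10}-t\}.$$
This holds for all $x\notin Z'$, the left side being zero in the case we
excluded. Integrate in $x$, and use (\ref{aver}) and (\ref{Zsmall}):
$$\nu(I)\leq(1+8t/L)^Q\,\nu(I^{10}-t)+\Theta.$$
Since $t\leq\sqrt L$, Theorem~\ref{mono} follows. \qed

\subsection{The case of graphs: proof of Theorem~\ref{main}}\label{secmain}

Constants may now depend on $X$. By the theorems of Gromov and Trofimov
\cite{Gr,Tr}, $\mathrm{Aut}(X)$ has a normal subgroup with finite orbits such
that the group induced on the quotient graph is finitely generated, virtually
nilpotent, and has finite vertex stabilizers. These orbits all have the same
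size, and the quotient map changes distances by a bounded amount. Bounded
changes of the radii are absorbed in the error term of the theorem, so it
suffices to treat the quotient. We may therefore assume that a finitely
generated torsion-free nilpotent group $\Gamma$ acts freely on $X$, with
$p<\infty$ orbits of vertices.

Let $N$ be the Malcev completion of $\Gamma$, with Haar measure normalized so
that $\Gamma$ has covolume $p$. Let $\iota:X\to\Gamma$ be an equivariant map
with $\iota(o)=1$. It is $p$-to-one. We need a power saving in Pansu's
theorem. Such estimates are known \cite{BL,Gi,Bo}. As any exponent will do, we
include the short argument, which follows \cite{Pa}.

\begin{lem}\label{pansu}
There are a polyhedral metric $d_N$ and constants $0<\alpha<1$, $c_X>0$ such
that
$$|d_X(x,y)-d_N(\iota x,\iota y)|\leq C(1+d_X(x,y))^{1-\alpha},\qquad
|B(n)|=c_Xn^d+O(n^{d-\alpha}).$$
\end{lem}

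\begin{proof}
Write the Lie algebra of $N$ as $\nn=V_1\oplus\cdots\oplus V_s$, where $V_j$
is a complement of $\nn^{j+1}$ in $\nn^j$. Identify $V_1$ with the
abelianization, and write $\bar g\in V_1$ for the image of $g\in N$. The
displacement of a path from $x$ to $y$ is
$\overline{\iota y}-\overline{\iota x}$. Consider the paths of length between
$1$ and $p$ whose endpoints lie in the same orbit. Let $v_1,\ldots,v_k$ be
their displacements divided by their lengths. These vectors span $V_1$. They
define a norm $\|\cdot\|_0$ on $V_1$, a polyhedral metric $d_N$, and a
homomorphism $\varphi:F\to N$. The map $\iota$ is a quasi-isometry.

Removing cycles in $\Gamma\backslash X$, we see that a path of length $l$ has
displacement of norm at most $l+C$. Conversely, running through each cycle a
suitable number of times, we find for each $g\in\Gamma$ some $g'\in\Gamma$
with $\bar g'=\bar g$ and $d_X(o,g'o)\leq\|\bar g\|_0+C$.

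Next, if $g_i,g_i'\in N$ are within $b$ of $1$ and $\bar g_i=\bar g'_i$, then
\begin{equation}\label{stab}
d_N(g_1\cdots g_m,\ g'_1\cdots g'_m)\leq Cbm^{1-1/s}.
\end{equation}
Indeed, lift $g_i$ and $g_i'$ to elements of $F$ of length at most $3b$ with
the same image under $\pi$, and dilate to make $b=1$. By the
Campbell--Hausdorff formula, the components of degree $j$ of the logarithms of
the two products differ by $O(m^{j-1})$. Applying $\delta_{1/m}$ gives
(\ref{stab}).

Cut a geodesic of $X$ of length $l$ into about $\sqrt l$ pieces of nearly
equal length, and replace each increment $g$ by $e^{\bar g}$. In the other
direction, cut a geodesic of $N$ in the same way, move the division points to
$\Gamma$, and replace each increment $g$ by $g'$. By (\ref{stab}), the first
estimate holds with $\alpha=1/(2s)$.

Let $\delta'_t$ act on $V_j$ as multiplication by $t^j$. The linear maps
$\varphi_t=\delta'_{1/t}\varphi\delta_t:\ff\to\nn$ satisfy
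$\varphi_t=\varphi_\infty+O(1/t)$, where $\varphi_\infty$ is onto and
preserves degrees. Hence, in logarithmic coordinates, $\varphi_tD(1)$ lies
between the two sets $\varphi_\infty D(1\pm Ct^{-1/s})$. So the ball
$\varphi D(t)$ of $N$ has volume $c_Xt^d(1+O(t^{-1/s}))$, where
$d=\sum j\dim V_j$. The second estimate now follows from the first.
\end{proof}

Let $\mu(I)$ be the number of vertices $x$ with $d_X(o,x)\in I$, and put
$\dens(I)=\mu(I)/|I|$. Let $\theta=\alpha/(8C_*)$. For $R$ large and
$n\geq4R$, we apply Theorem~\ref{mono} at the level $2R$, with
$$A=\iota(B(n-2R)),\qquad\eta=R^{1-\alpha},\qquad L=R^{4\theta}.$$
Shift $\nu$ by $n-2R$. By Lemma~\ref{pansu}, $\mu(I)\leq\nu(I^{C\eta})$ and
$\nu(I)\leq\mu(I^{C\eta})$ for all intervals $I\subset[n-R,n+R]$. So for every
interval $I\ni n$ of length at most $\eta R^\theta$, and for
$0\leq t\leq\eta R^{2\theta}$,
\begin{equation}\label{step}
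\mu(I)\leq(1+CR^{-2\theta})\,\mu(I^{C\eta}-t)+C\eta\,\Theta.
\end{equation}
Here $\Theta$ is the supremum of $\dens$ over the subintervals of $[n-R,n+R]$
of length at least $\eta R^{2\theta}$.

\medskip
\noindent\textbf{Upper bound.} Given $I\ni n$, define $R$ by
$|I|=\eta R^\theta=R^{1-\alpha+\theta}$. Note that $R\geq|I|$. Average
(\ref{step}) over $t$. Each point lies in $I^{C\eta}-t$ for a set of $t$ of
measure at most $|I|+C\eta$. The union of these intervals has length
$\eta R^{2\theta}(1+O(R^{-\theta}))$. Hence
$\dens(I)\leq(1+CR^{-\theta})\Theta$. So there is an interval
$I'\subset[n-R,n+R]$ with
$$|I'|\geq R^\theta|I|\quad\text{and}\quad
\dens(I)\leq(1+CR^{-\theta})\dens(I').$$

Now fix a large $n$ and let $I=(n,n+r]$, where
$r_0\leq r\leq n^{1-\alpha+\theta/2}$ and $r_0$ is a large constant. Iterate
$I\mapsto I'$ until the length exceeds $n^{1-\alpha+\theta/2}$. The successive
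values of $R$ at least double, and they lie between $r$ and $n^{1-\theta/2}$.
So the product of the factors is $1+O(r^{-\theta})$, and all the intervals lie
within $O(n^{1-\theta/2})$ of $n$. By Lemma~\ref{pansu}, the last interval has
density $c_Xdn^{d-1}(1+O(n^{-\theta/2}))$. Therefore
\begin{equation}\label{upper}
\dens(I)\leq c_Xdn^{d-1}(1+Cr^{-\theta/2}).
\end{equation}
Taking $r=r_0$, we obtain $|S(n)|\leq Cn^{d-1}$ for all $n\geq1$. In
particular, $\Theta\leq Cn^{d-1}$ in (\ref{step}).

\medskip
\noindent{\bf Lower bound.} Let $I$ and $R$ be related as before. Let $I^-$ be
obtained by shortening $I$ by $C\eta$ at each end. Applying (\ref{step}) to
$I^-+t$ gives
$$\mu(I^-+t)\leq(1+CR^{-2\theta})\mu(I)+C\eta n^{d-1}.$$
Average over $t\in[0,\eta R^{2\theta}]$. There is an interval
$I'\subset[n-R,n+R]$, of length $\eta R^{2\theta}-|I|$, each point of which
lies in $I^-+t$ for a set of $t$ of measure $|I^-|$. Hence
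$$\dens(I)\geq\dens(I')-CR^{-\theta}n^{d-1}.$$
The same iteration now yields, for $I=(n,n+r]$,
\begin{equation}\label{lower}
\dens(I)\geq c_Xdn^{d-1}(1-Cr^{-\theta/2}).
\end{equation}

Inequalities (\ref{upper}) and (\ref{lower}) prove the theorem, with
$\eps=\theta/2$, for $r_0\leq r\leq n^{1-\alpha+\theta/2}$. For $r<r_0$ it
follows from $|S(n)|\leq Cn^{d-1}$. For $n^{1-\alpha+\theta/2}<r\leq n$ it
follows from Lemma~\ref{pansu}, since then
$n^{d-\alpha}\leq r^{1-\theta/2}n^{d-1}$. \qed

\end{document}
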